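# Aspherical Manifolds Whose Volume Can Vanish in a Gromov–Hausdorff Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge 4$ we construct a closed aspherical $n$-manifold on which each Riemannian metric is a Gromov–Hausdorff limit of metrics with volume tending to zero. This gives a negative answer to Ivanov's question whether volume is lower semicontinuous on aspherical, or on essential, manifolds. The dimension is optimal. The main step is the construction of a closed aspherical $4$-manifold with a $\pi_1$-surjective self-map that factors through a $2$-complex.

## 1. Introduction

Under a lower Ricci curvature bound, volume is continuous along Gromov–Hausdorff convergent sequences of closed $n$-manifolds with a smooth $n$-dimensional limit [Co]. Without such a bound, volume is easily lost in the limit. It is much less clear whether volume can be gained. We say that *volume is lower semicontinuous on* a closed smooth manifold $M$ if
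$$(M,g_k)\xrightarrow{\ GH\ }(M,g)\quad\Longrightarrow\quad \operatorname{Vol}(M,g)\le\liminf_{k\to\infty}\operatorname{Vol}(M,g_k)$$
for all Riemannian metrics $g_k,g$ on $M$.

Ivanov [Iv] showed that this property depends on the topology of $M$. It holds for surfaces, and whenever $M$ admits a map of nonzero degree to $T^n$ or of odd degree to $\mathbb{RP}^n$. It fails for $S^n$ when $n\ge3$. His two sufficient conditions imply that $M$ is essential in the sense of Gromov [Gr], and he asked:

> *Is volume lower semicontinuous on every closed aspherical manifold? Is it so on every essential manifold?*

Closed aspherical manifolds are essential, so the following theorem answers both questions.

**Theorem A.** *For every $n\ge4$ there is a closed, oriented, aspherical smooth $n$-manifold $M$ with the following property. For every Riemannian metric $g$ on $M$ there are Riemannian metrics $g_k$ on $M$ such that*
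$$(M,g_k)\xrightarrow{\ GH\ }(M,g)\qquad\text{and}\qquad\operatorname{Vol}(M,g_k)\to0 .$$

Theorem A is a consequence of the next two results. The first one contains the main construction.

**Theorem B.** *For every $n\ge4$ there is a closed, oriented, aspherical smooth $n$-manifold $M$ with a $\pi_1$-surjective map $f:M\to M$ that factors through a finite complex of dimension $n-2$. In particular, $\deg f=0$.*

**Theorem C.** *Let $M$ be a closed, connected, oriented smooth $n$-manifold.*

1. *If every $\pi_1$-surjective self-map of $M$ has nonzero degree, then volume is lower semicontinuous on $M$.*
2. *If $n\ge3$ and $M$ has a $\pi_1$-surjective self-map of degree zero, then every Riemannian metric on $M$ is a Gromov–Hausdorff limit of metrics on $M$ whose volumes tend to zero.*

We also obtain the exact range of dimensions.

**Corollary D.** *Volume is lower semicontinuous on all closed, oriented, aspherical $n$-manifolds if and only if $n\le3$.*

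Part (1) of Theorem C is Ivanov's degree argument. Part (2) extends his examples on spheres, and it follows Ferry and Okun [FO] in using maps with connected fibres to approximate metrics. Our account of [Iv], including the question above, is from memory, so we reprove everything that we need from it.

We know of no earlier essential manifold on which semicontinuity fails, and of no earlier aspherical manifold with a $\pi_1$-surjective self-map of degree zero. The fundamental group of such an aspherical manifold is not Hopfian, which relates Theorem B to Problem 5.26 in Kirby's list [Ki]. Theorem A needs more than the failure of the Hopf property, since the epimorphism has to kill the fundamental class. We make no claim about self-maps of degree one.

The proof of Theorem B combines the Baumslag–Solitar group [BS], Davis's reflection group trick [D1], and gluings along tori as in higher dimensional graph manifolds [FLS]. The colouring that we use is modelled on the three-colouring of the ideal right-angled $24$-cell, see [KM]. The new point is to make the whole fundamental group of a closed aspherical manifold generated by the Baumslag–Solitar group together with letters that remain free in a quotient.

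**Organization.** Section 2 collects the tools that we use. In Section 3 we prove Theorem C. In Section 4 we prove Theorem B, and then deduce Theorem A and Corollary D.

## 2. Preliminaries

### 2.1. Maps of manifolds

A surjective map between compact metric spaces is *monotone* if its fibres are connected. The preimage of a compact connected set under such a map is connected.

**Theorem 2.1** (Walsh [Wa]). *Every $\pi_1$-surjective map from a compact connected PL manifold of dimension at least $3$ to a compact connected polyhedron is homotopic to a monotone surjection.*

**Theorem 2.2** (Hopf, see [Ep]). *A map of degree zero between closed, connected, oriented $n$-manifolds, $n\ge3$, is homotopic to a map that is not surjective.*

### 2.2. Graphs of aspherical spaces

Suppose that aspherical complexes are glued along disjoint connected subcomplexes that are aspherical and $\pi_1$-injective. Then the resulting space, if connected, is aspherical. Its fundamental group is that of the corresponding graph of groups, and the vertex groups inject [ScW].

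After choosing a maximal tree, this group is generated by the vertex groups and one stable letter for each edge outside the tree. By choosing base paths, we may use any prescribed representatives of the conjugacy classes of the edge groups.

### 2.3. The reflection group trick

Let $\hat W$ be a contractible PL manifold, and let $\hat L$ be a flag PL triangulation of a union of components of $\partial\hat W$. For a vertex $v$ of $\hat L$, let $D_v$ be its dual cell, that is, its closed star in the barycentric subdivision.

Given a set $V$ of vertices, let $R$ be the right-angled Coxeter group with generators $s_v$, $v\in V$, in which $s_v$ and $s_w$ commute when $v$ and $w$ are adjacent. Any subset of the generators generates the right-angled Coxeter group of the induced subgraph. Put
$$U=(R\times\hat W)/\!\sim,\qquad (w,x)\sim(w',x)\iff w^{-1}w'\in\langle s_v: v\in V,\ x\in D_v\rangle .$$
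The images of the sets $\{w\}\times\hat W$ are called *chambers*.

**Lemma 2.3** (Davis [D1], [D2, Chapters 8 and 11]). *The space $U$ is a contractible PL manifold. Its boundary is the union of the translates of the closure of $\partial\hat W\setminus\bigcup_{v\in V}D_v$.*

*Proof.* Locally, $U$ is obtained by reflecting an orthant in some of its walls. This gives the manifold structure and the boundary.

A compact subset of $U$ lies in the union of the chambers indexed by a subgroup generated by finitely many $s_v$. Add these chambers in order of word length. For $w\ne1$, the chamber of $w$ meets the earlier ones in the union of those $wD_v$ for which $ws_v$ is shorter than $w$. These vertices $v$ form a nonempty clique, and hence span a simplex, so this union is contractible. Every stage is therefore contractible, and so is $U$. ∎

### 2.4. The Baumslag–Solitar group

Throughout, let
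$$G=\langle a,b\mid ba^2b^{-1}=a^3\rangle,\qquad c=[a,bab^{-1}].$$
The presentation complex of $G$ is a graph of circles, so it is aspherical and $G$ is torsion-free. By Britton's lemma $c\neq1$, so $c$ has infinite order.

Define $\varphi:G\to G$ by $\varphi(a)=a^2$ and $\varphi(b)=b$. Since $a=ba^2b^{-1}a^{-2}$ and $\varphi(c)=[a^2,a^3]$, we have
$$\varphi(G)=G,\qquad \varphi(c)=1. \tag{2.1}$$

## 3. Volume and self-maps

In this section we prove Theorem C. We write $d$ for the distance of the limit metric $g$.

### 3.1. Nonzero degree

*Proof of Theorem C (1).* Suppose that $(M,g_k)\to(M,g)$, and let $d_k$ be the distance of $g_k$. Start with a Gromov–Hausdorff approximation and restrict it to the vertices of a fine triangulation of $(M,g_k)$. Extend it over the simplices by the centre of mass of $g$. For large $k$ this gives continuous maps $\phi_k:(M,g_k)\to(M,g)$ with distortion at most $\varepsilon_k$ and $\varepsilon_k$-dense image, where $\varepsilon_k\to0$.

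These maps are $\pi_1$-surjective for large $k$. Indeed, cut a loop in the target into arcs of length at most $\varepsilon_k$. Choose approximate preimages of the division points and join consecutive ones by shortest paths. The image of the resulting loop is $O(\varepsilon_k)$-close to the given loop, and hence homotopic to it. By assumption, then, $\deg\phi_k\ne0$.

Fix $0<\eta<1$. Up to a set of volume less than $\eta$, cover $(M,g)$ by finitely many disjoint closed coordinate cubes $Q$ whose charts $x:Q\to[0,\ell_Q]^n$ are $(1+\eta)$-bi-Lipschitz for $d$. For one such cube, define
$$y^i(p)=\min_{p'\in\phi_k^{-1}(Q)}\big(x^i(\phi_k(p'))+(1+\eta)\,d_k(p,p')\big),\qquad i=1,\dots,n.$$
Each $y^i$ is $(1+\eta)$-Lipschitz, and $|y^i-x^i\circ\phi_k|<2\varepsilon_k$ on $\phi_k^{-1}(Q)$.

Let $z\in[2\varepsilon_k,\ell_Q-2\varepsilon_k]^n$. The linear homotopy from $x\circ\phi_k$ to $y$ avoids $z$ on the frontier of $\phi_k^{-1}(\operatorname{int}Q)$. So the degree of $y$ over $z$ on this open set is $\pm\deg\phi_k\neq0$, and $z$ lies in its image. Since $|\operatorname{Jac}y|\le(1+\eta)^n$, we obtain
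$$(\ell_Q-4\varepsilon_k)^n\le(1+\eta)^n\operatorname{Vol}_{g_k}\big(\phi_k^{-1}(Q)\big).$$
We also have $\operatorname{Vol}_g(Q)\le(1+\eta)^n\ell_Q^n$. Sum over the cubes, let $k\to\infty$, and then let $\eta\to0$. ∎

### 3.2. Degree zero

**Proposition 3.1.** *Let $(M,g)$ be a closed connected Riemannian $n$-manifold, $n\ge3$. Suppose that some $\pi_1$-surjective map $f:M\to M$ factors, up to homotopy, through a complex of dimension less than $n$. Then $(M,g)$ is a Gromov–Hausdorff limit of metrics on $M$ whose volumes tend to zero.*

*Proof.* Fix $\varepsilon>0$ with $10\varepsilon$ less than the injectivity radius of $g$. We will pull $g$ back by a map that has small Jacobian and that lifts enough geodesics.

**Step 1: a map with small Jacobian.** Take a smooth triangulation of $M$ whose simplices have diameter less than $\varepsilon$, and let $S$ be its $(n-1)$-skeleton. Then $S$ is $\varepsilon$-dense, and $\pi_1S=\pi_1M$. By cellular approximation, $f$ is homotopic to a $\pi_1$-surjective map into $S$. Theorem 2.1 gives a monotone surjection $m:M\to S$.

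Approximate $m$ by a piecewise smooth map into $S$. Its Jacobian vanishes almost everywhere. Smoothing it, uniformly and in $W^{1,n}$, gives a smooth map $h:M\to M$ with
$$\sup_x d(h(x),m(x))<\varepsilon,\qquad\int_M|\operatorname{Jac}h|<\varepsilon .$$
Choose $\delta>0$ with $\delta\operatorname{Lip}(h)\le\varepsilon$. Choose finitely many points $x_i$ such that the open balls $B(x_i,\delta)$ cover $M$.

**Step 2: approximate lifts of geodesics.** For $i<j$, let $\gamma=\gamma_{ij}:[0,1]\to M$ be a minimizing geodesic from $h(x_i)$ to $h(x_j)$. We claim that there is a path $\sigma=\sigma_{ij}$ from $x_i$ to $x_j$ with
$$d\big(h(\sigma(s)),\gamma(s)\big)<4\varepsilon\qquad\text{for all }s\in[0,1]. \tag{3.1}$$

Let $p_l=\gamma(l/J)$ for $0\le l\le J$, where $J$ is so large that consecutive points are less than $\varepsilon$ apart. Let $S_l$ be the intersection of $S$ with the union of the closed simplices that meet $\bar B(p_l,\varepsilon)$. The set $S_l$ is compact and connected, and it lies in $B(p_l,2\varepsilon)$. Consecutive sets $S_l$ intersect. Moreover $m(x_i)\in S_0$ and $m(x_j)\in S_J$.

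Since $m$ is monotone, $m^{-1}(S_l)$ is connected. It therefore lies in one path component of the open set $h^{-1}(B(p_l,3\varepsilon))$. Consecutive components intersect, the first contains $x_i$, and the last contains $x_j$. A path that runs through the $l$-th component at the times $|s-l/J|\le 1/(2J)$ satisfies (3.1).

Since $n\ge3$, we can perturb the paths $\sigma_{ij}$ to pairwise disjoint smooth embedded arcs that avoid all the points $x_l$. We do so keeping (3.1), and moving the endpoints by less than $\delta$.

**Step 3: making the lifts exact.** Near each arc $\sigma$ choose coordinates in which $\sigma(s)=(s,0,\dots,0)$. Let $\varrho$ be the Euclidean distance to this segment. Extend $\gamma$ as a geodesic and put
$$\xi(x)=\exp_{h(x)}^{-1}\gamma(x^1),\qquad E(x,\lambda)=\exp_{h(x)}\big(\lambda\,\xi(x)\big),\quad 0\le\lambda\le1 .$$
By (3.1), on a small compact neighbourhood of the arc these maps are smooth and satisfy $|\partial_\lambda E|=|\xi|<4\varepsilon$. There we also have $|\partial_xE|\le C$ for some constant $C$.

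Fix $r_0>0$ so small that the following hold:

- the tubes $\{\varrho\le r_0\}$ lie in these neighbourhoods, are pairwise disjoint, and avoid the points $x_l$;
- the radial segments from an arc to the boundary of its tube have $g$-length less than $\min\{\delta,\varepsilon/C\}$.

Let $\psi:[0,\infty)\to[0,1]$ be smooth and nonincreasing, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. For $0<r<r_0$ define
$$h_r(x)=E\big(x,\psi(\varrho(x)/r)\big)$$
in the tubes, and $h_r=h$ elsewhere. This map is $C^1$, it is $4\varepsilon$-close to $h$, and $h_r\circ\sigma_{ij}=\gamma_{ij}$.

On $\{\varrho\le r\}$, the differential of $h_r$ is the sum of a bounded map and a map of rank one and norm $O(1/r)$. Hence $|\operatorname{Jac}h_r|=O(1/r)$ there. These sets have volume $O(r^{n-1})$, so for small $r$,
$$\int_M|\operatorname{Jac}h_r|<\varepsilon+O(r^{n-2})<2\varepsilon. \tag{3.2}$$

**Step 4: distances.** Call the $g$-length of the image of a path under $h_r$ its *$h_r$-length*. We claim that, for small $r$, every $x\in B(x_i,\delta)$ is joined to $x_i$ by a path of $h_r$-length less than $8\varepsilon$ and $g$-length less than $4\delta$.

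If $x$ lies in a tube, first move radially to $\{\varrho=r_0\}$. The cutoff function is monotone along this segment, so its $h_r$-length is less than $\varepsilon+4\varepsilon$.

We are now at a point of $\bar B(x_i,2\delta)$ outside the open $r_0$-tubes. Each point of this compact set is joined to $x_i$ by a path of $g$-length less than $3\delta$ that avoids the arcs, because $n\geq 3$. By compactness, these paths can be chosen to avoid a fixed neighbourhood of the arcs. For small $r$ we have $h_r=h$ along them, so their $h_r$-length is less than $3\varepsilon$. This proves the claim.

Now let $x\in B(x_i,\delta)$ and $y\in B(x_j,\delta)$. If $i\ne j$, travel from $x$ to $x_i$, then to the corresponding end of $\sigma_{ij}$, along this arc, then to $x_j$, and finally to $y$. The $h_r$-length of this path is at most
$$d(h(x_i),h(x_j))+32\varepsilon\le d(h_r(x),h_r(y))+48\varepsilon .$$
If $i=j$, the path through $x_i$ satisfies the same bound. All these paths have $g$-length at most some constant $B$.

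**Step 5: the metric.** For $\mu>0$, let $g'=h_r^*g+\mu^2g$. This is a continuous Riemannian metric, and Step 4 gives
$$d(h_r(x),h_r(y))\le d_{g'}(x,y)\le d(h_r(x),h_r(y))+48\varepsilon+\mu B .$$
The image of $h_r$ is $6\varepsilon$-dense, because $h_r$ is $5\varepsilon$-close to $m$. As $\mu\to0$, the volume of $g'$ tends to the integral in (3.2). So for small $\mu$,
$$d_{GH}\big((M,g'),(M,g)\big)<100\varepsilon,\qquad\operatorname{Vol}(M,g')<2\varepsilon .$$
Both inequalities persist when $g'$ is replaced by a sufficiently $C^0$-close smooth metric. ∎

*Proof of Theorem C (2).* By Theorem 2.2, the given map is homotopic to one that misses a point. The complement of a point in $M$ has the homotopy type of a complex of dimension less than $n$. Apply Proposition 3.1. ∎

## 4. The proofs of Theorems A and B

Theorem B will follow from the next statement.

**Theorem 4.1.** *There are a closed, oriented, aspherical smooth $4$-manifold $M$, a free group $F$ of finite rank, and epimorphisms*
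$$\pi_1M\xrightarrow{\ \alpha\ }G*F\xrightarrow{\ \beta\ }\pi_1M .$$

We construct $M$ in two stages. First we build an aspherical manifold $N$ whose fundamental group is generated by $G$ and the groups of its boundary tori. Then we close up $N$ so that all these tori are generated by $c$ and by stable letters. We work in the PL category until the last step.

### 4.1. A manifold with toral boundary

**Proposition 4.2.** *There are a compact, oriented, aspherical $4$-manifold $N$, an inclusion $G\subset\pi_1N$, and a homomorphism $\theta:\pi_1N\to G$ with the following properties.*

1. *The boundary of $N$ consists of $\pi_1$-injective $3$-tori $T_0,\dots,T_k$.*
2. *For suitable representatives $A_j$ of their fundamental groups, $\pi_1N$ is generated by $G,A_0,\dots,A_k$.*
3. *The element $c\in G$ is a primitive element of $A_0$.*
4. *We have $\theta|_G=\varphi$, and $\theta(A_j)=1$ for all $j$.*

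The proof occupies the rest of this subsection. We begin with a triangulation.

**Lemma 4.3.** *Every closed $3$-manifold has a flag triangulation $L$ whose vertices are coloured by $0,1,2,3$ so that:*

- *each tetrahedron has one vertex of each colour;*
- *the link of each vertex of colour $0$ is the boundary of an octahedron, with opposite vertices of the same colour.*

*Proof.* Take the barycentric subdivision of any triangulation. Say that a vertex has type $i$ if it is the barycentre of an $i$-simplex. Each tetrahedron contains exactly one edge $vv'$ with endpoints of types $0$ and $2$. The link of this edge is a $4$-cycle. It consists of two vertices of type $1$ and two of type $3$, because a vertex of a triangle lies on two of its edges and a triangle lies in two tetrahedra.

Let $L$ be obtained by subdividing all these edges at their midpoints. Give colour $0$ to the midpoints, colour $1$ to types $0$ and $2$, colour $2$ to type $1$, and colour $3$ to type $3$. The link of the midpoint of $vv'$ is the join of $\{v,v'\}$ with the $4$-cycle. Both listed properties follow.

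It remains to check that $L$ is flag. Vertices of the same colour are never adjacent. So a clique containing a midpoint contains at most one vertex from each opposite pair in its link, and it spans a simplex. A clique without a midpoint spans a simplex of the barycentric subdivision that contains no subdivided edge. This is again a simplex of $L$. ∎

**The chamber.** Let $W_0$ be an oriented $4$-dimensional handlebody with one $0$-handle, two $1$-handles and one $2$-handle, realizing the presentation of $G$. It is aspherical. Dually, $W_0$ is built from its boundary with handles of index at least $2$. Hence $\partial W_0$ is connected and $\pi_1\partial W_0\to G$ is onto.

Choose a knot in $\partial W_0$ representing $c$, and a coordinate circle in $T^3\times\{0\}\subset T^3\times[0,1]$. Identify their solid torus neighbourhoods by an orientation-reversing homeomorphism, and call the result
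$$W=W_0\cup\big(T^3\times[0,1]\big).$$
Since $c$ has infinite order, $W$ is aspherical, with
$$\pi:=\pi_1W=G*_{\langle c\rangle}A_0,\qquad A_0=\mathbb Z^3,$$
and $c$ is primitive in $A_0$.

The boundary of $W$ has two components. One is $T_0=T^3\times\{1\}$, with fundamental group $A_0$. The other, $Y$, is the union of the exteriors of the two knots. The fundamental group of a knot exterior surjects onto that of the ambient $3$-manifold, so $\pi_1Y\to\pi$ is onto.

**The reflections.** Triangulate $Y$ by $L$ as in Lemma 4.3. Let $\hat W$ be the universal cover of $W$, and let $\hat L$ be the lift of $L$. Then $\hat L$ is flag, and it is connected because $\pi_1Y\to\pi$ is onto.

Apply Lemma 2.3, with $V$ the set of vertices of colours $1,2,3$. We obtain a Coxeter group $R$ and a contractible manifold $U$. The group $\pi$ permutes the generators of $R$, and $R\rtimes\pi$ acts properly on $U$ by
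$$(w,\gamma)\cdot[w',x]=[w\,\gamma(w'),\gamma x].$$
The stabilizer of $[1,x]$ is generated by the $s_v$ with $x\in D_v$. These vertices $v$ have distinct colours.

Let $\chi:R\rtimes\pi\to(\mathbb Z/2)^3$ be trivial on $\pi$ and send $s_v$ to the basis vector indexed by the colour of $v$. Put
$$R'=R\cap\ker\chi,\qquad\Lambda=\ker\chi=R'\rtimes\pi,\qquad N=U/\Lambda .$$
The map $\chi$ is injective on point stabilizers, so $\Lambda$ acts freely. Thus $N$ is an aspherical manifold with $\pi_1N=\Lambda$. It consists of eight copies of $W$ indexed by $(\mathbb Z/2)^3$. We orient it by giving each copy the sign determined by the parity of its index.

For a vertex $q$ of $\hat L$ of colour $0$, let $R_q\subset R$ be generated by the six vertices of its link. Then $R_q$ is a product of three infinite dihedral groups. The subgroup $C_q=R_q\cap R'\cong\mathbb Z^3$ is generated by the products $s_vs_{v'}$ over the three opposite pairs.

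**Lemma 4.4.** *The boundary of $N$ consists of $\pi_1$-injective $3$-tori. Eight of them are copies of $T_0$, and their groups are conjugate to $A_0$ in $R\rtimes\pi$. The others correspond to the $\pi$-orbits of vertices $q$ of colour $0$, and their groups are the $C_q$.*

*Proof.* The components of the preimage of $T_0$ in $\hat W$ are copies of $\mathbb R^3$ that meet no cell $D_v$. Their translates are components of $\partial U$, and they give the first eight tori.

The rest of $\partial U$ is made of translates of the cells $D_q$. Such a cell is a cube, whose facets are its intersections with the $D_v$ for $v$ in the link of $q$. So the component of $\partial U$ containing $D_q$ is $R_qD_q$, which is $\mathbb R^3$ tiled by cubes. Since $\pi$ acts freely on vertices, the stabilizer of this component in $R\rtimes\pi$ is $R_q$. Its stabilizer in $\Lambda$ is therefore $C_q$, which acts by translations. As $\chi(R_q)=(\mathbb Z/2)^3$, each $\pi$-orbit of vertices $q$ gives exactly one torus.

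All components of $\partial U$ are simply connected, so the tori are $\pi_1$-injective. ∎

The octahedral links were chosen for the sake of the next lemma.

**Lemma 4.5.** *The subgroups $C_q$ generate $R'$.*

*Proof.* Let $H\subset R'$ be the subgroup that they generate. Every tetrahedron of $\hat L$ has the form $q*\tau$, where $q$ has colour $0$ and $\tau$ is a triangle with colours $1,2,3$. Let $R_\tau\subset R_q$ be generated by the vertices of $\tau$. The map $\chi$ restricts to an isomorphism $R_\tau\to(\mathbb Z/2)^3$. Hence $R_q=C_qR_\tau$, and so
$$HR_\tau=HR_q$$
as subsets of $R$. Assign this subset to the tetrahedron $q*\tau$.

Two tetrahedra with a common triangle have the same $q$ or the same $\tau$. They are therefore assigned the same subset. Since $\hat L$ is a connected manifold, a single subset $\Omega$ is assigned to all tetrahedra.

Every $v\in V$ lies in some $\tau$, so $\Omega s_v=HR_\tau s_v=\Omega$. Thus $\Omega=R$, that is, $R=HR_\tau$. Since $R_\tau\cap R'$ is trivial, $R'=H$. ∎

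*Proof of Proposition 4.2.* Part (1) is Lemma 4.4, where $T_0$ denotes the copy in the chamber indexed by $0$. Part (3) holds by the construction of $W$.

We have $\gamma C_q\gamma^{-1}=C_{\gamma q}$ for $\gamma\in\pi$. So by Lemma 4.5, the group $\Lambda=R'\rtimes\pi$ is generated by $\pi$ and one $C_q$ from each orbit. Since $\pi$ is generated by $G$ and $A_0$, Part (2) follows.

By (2.1), there is a homomorphism $\pi=G*_{\langle c\rangle}A_0\to G$ that equals $\varphi$ on $G$ and is trivial on $A_0$. Compose it with the projection $R\rtimes\pi\to\pi$, and let $\theta$ be the restriction to $\Lambda$. The composition kills $R$ and all conjugates of $A_0$. This gives Part (4). ∎

### 4.2. Closing up the boundary

For $p\ge1$, let $\Sigma_p$ be a sphere with $p+2$ holes. Denote its boundary loops by $u_1,\dots,u_p,y,y'$, so that $u_1\cdots u_p\,yy'=1$. Let $e,e'$ be a basis of $\pi_1T^2$.

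In $\Sigma_p\times T^2$, glue the torus $y\times T^2$ to the torus $y'\times T^2$ by the linear map
$$e\mapsto e',\qquad e'\mapsto y',\qquad y\mapsto e^{\pm1}.$$
Choose the sign so that the resulting manifold $P_p$ is orientable. It is aspherical, and its boundary consists of $p$ $\pi_1$-injective tori with groups $\langle u_i,e,e'\rangle$. Let $t$ be the stable letter of the gluing.

**Lemma 4.6.**

1. *The subgroup $\langle t,e\rangle$ contains $e'$.*
2. *The group $\pi_1P_p$ is generated by $t$, $e$, and any $p-1$ of the $u_i$.*
3. *There is a retraction $\pi_1P_p\to\langle t\rangle\cong\mathbb Z$ that kills all the boundary tori.*

*Proof.* We have $e'=tet^{-1}$, $y'=te't^{-1}$ and $y=t^{-1}e^{\pm1}t$. Together with the relation $u_1\cdots u_p\,yy'=1$, this proves (1) and (2). For (3), kill $\pi_1(\Sigma_p\times T^2)$. ∎

*Proof of Theorem 4.1.* Take $N$ from Proposition 4.2, together with the following pieces:

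- a copy $P^0$ of $P_{k+1}$, with exposed boundary loops $u_0,\dots,u_k$, fibre basis $e,e'$, and stable letter $t_0$;
- for $1\le j\le k$, a copy $P^j$ of $P_2$, with exposed boundary loops $v_j,w_j$, fibre basis $e_j,e_j'$, and stable letter $t_j$.

Orient all the pieces. Every isomorphism between the fundamental groups of two $3$-tori is induced by a homeomorphism. We make the following gluings, choosing each to reverse orientation.

**(a)** Glue the torus $\langle u_0,e,e'\rangle$ of $P^0$ to $T_0$ so that $e\mapsto c$. This is possible because $c$ is primitive in $A_0$.

**(b)** For $1\le j\le k$, glue the torus $\langle v_j,e_j,e'_j\rangle$ of $P^j$ to the torus $\langle u_j,e,e'\rangle$ of $P^0$ by
$$e_j\mapsto e,\qquad e_j'\mapsto u_j,\qquad v_j\mapsto(e')^{\pm1}.$$

**(c)** For $1\le j\le k$, glue the torus $\langle w_j,e_j,e'_j\rangle$ of $P^j$ to $T_j$ by any such homeomorphism.

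The result is a closed, oriented PL $4$-manifold $M$. It is aspherical by Subsection 2.2. Like every PL $4$-manifold, it has a smooth structure.

The gluings (a) and (b) form a maximal tree in the graph of spaces. The gluings (c) give stable letters $z_1,\dots,z_k$, which we choose so that
$$z_j\,\langle w_j,e_j,e'_j\rangle\,z_j^{-1}=A_j .$$
Let $F$ be the free group on the symbols $t_0,\dots,t_k,z_1,\dots,z_k$.

*The map $\alpha$.* On $\pi_1N$, let $\alpha=\theta$. On $\pi_1P^j$, let $\alpha$ be the retraction onto $\langle t_j\rangle$ from Lemma 4.6. Finally, let $\alpha(z_j)=z_j$. Each torus used in (a), (b) or (c) is killed from both sides. So these assignments define a homomorphism $\alpha:\pi_1M\to G*F$. It is onto, because $\theta(G)=\varphi(G)=G$.

*The map $\beta$.* Let $\beta:G*F\to\pi_1M$ be the inclusion on $G$, and let it send each symbol to the element of the same name. We show that its image $\Gamma$ is all of $\pi_1M$.

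1. By (a), $e=c\in G\subset\Gamma$. By Lemma 4.6 (1), also $e'\in\Gamma$.
2. Let $1\le j\le k$. By (b), $\Gamma$ contains $e_j=e$ and $v_j=(e')^{\pm1}$. By Lemma 4.6 (2), it contains $\pi_1P^j$.
3. In particular, $u_j=e_j'\in\Gamma$ for $1\le j\le k$. By Lemma 4.6 (2), $\Gamma$ contains $\pi_1P^0$.
4. By (a), $A_0\subset\Gamma$. By (c), $A_j\subset z_j(\pi_1P^j)z_j^{-1}\subset\Gamma$ for $j\geq1$.
5. By Proposition 4.2 (2), $\pi_1N\subset\Gamma$.

Thus $\Gamma$ contains all the vertex groups and all the stable letters, and $\beta$ is onto. ∎

### 4.3. Conclusion

*Proof of Theorem B.* Let $M$ be as in Theorem 4.1. Let $X$ be the wedge of the presentation complex of $G$ with $2k+1$ circles. This is a finite aspherical $2$-complex with fundamental group $G*F$. Since $X$ and $M$ are aspherical, $\alpha$ and $\beta$ are induced by maps $M\to X\to M$. Their composition $f$ is $\pi_1$-surjective, which settles the case $n=4$.

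For $n>4$, take the self-map $f\times\mathrm{id}$ of $M\times T^{n-4}$. It is $\pi_1$-surjective and factors through $X\times T^{n-4}$. In every case the degree is zero, because a complex of dimension $n-2$ has no $n$-dimensional homology. ∎

*Proof of Theorem A.* Apply Proposition 3.1 to the manifold and the map of Theorem B. ∎

*Proof of Corollary D.* For $n\ge4$, use Theorem A. Now let $M$ be closed, oriented and aspherical of dimension at most $3$. Then $\pi_1M$ is residually finite. In dimension $3$ this follows from [He] and geometrization. By Mal'cev's theorem, a finitely generated residually finite group is Hopfian. So every $\pi_1$-surjective self-map of $M$ is a homotopy equivalence and has degree $\pm1$. Apply Theorem C (1). ∎

**Remark 4.7.** The last argument applies in every dimension to closed, oriented, aspherical manifolds with Hopfian fundamental group. Some group-theoretic input such as (2.1) is therefore unavoidable in Theorem A.

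## References

[BS] G. Baumslag and D. Solitar, *Some two-generator one-relator non-Hopfian groups*, Bull. Amer. Math. Soc. 68 (1962), 199–201.

[Co] T. H. Colding, *Ricci curvature and volume convergence*, Ann. of Math. 145 (1997), 477–501.

[D1] M. W. Davis, *Groups generated by reflections and aspherical manifolds not covered by Euclidean space*, Ann. of Math. 117 (1983), 293–324.

[D2] M. W. Davis, *The Geometry and Topology of Coxeter Groups*, Princeton University Press, 2008.

[Ep] D. B. A. Epstein, *The degree of a map*, Proc. London Math. Soc. 16 (1966), 369–383.

[FLS] R. Frigerio, J.-F. Lafont and A. Sisto, *Rigidity of high dimensional graph manifolds*, Astérisque 372 (2015).

[FO] S. Ferry and B. Okun, *Approximating topological metrics by Riemannian metrics*, Proc. Amer. Math. Soc. 123 (1995), 1865–1872.

[Gr] M. Gromov, *Filling Riemannian manifolds*, J. Differential Geom. 18 (1983), 1–147.

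[He] J. Hempel, *Residual finiteness for 3-manifolds*, in Combinatorial Group Theory and Topology, Ann. of Math. Stud. 111 (1987), 379–396.

[Iv] S. V. Ivanov, *Gromov–Hausdorff convergence and volumes of manifolds*, Algebra i Analiz 9 (1997), no. 5, 65–83. English translation in St. Petersburg Math. J. 9 (1998).

[Ki] R. Kirby (ed.), *Problems in low-dimensional topology*, in Geometric Topology (Athens, GA, 1993), AMS/IP, 1997.

[KM] A. Kolpakov and B. Martelli, *Hyperbolic four-manifolds with one cusp*, Geom. Funct. Anal. 23 (2013), 1903–1933.

[ScW] P. Scott and C. T. C. Wall, *Topological methods in group theory*, in Homological Group Theory, London Math. Soc. Lecture Note Ser. 36 (1979), 137–203.

[Wa] J. J. Walsh, *Monotone and open mappings on manifolds. I*, Trans. Amer. Math. Soc. 209 (1975), 419–432.
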